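\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\For}{\mathcal{F}}
\newcommand{\Norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\Isom}{\operatorname{Isom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Schottky Subgroups and the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that when a non-abelian free group acts properly and non-elementarily on a Gromov hyperbolic space with finite critical exponent, that exponent is the supremum of the exponents of its convex cocompact subgroups, however distorted the action is. Convex cocompact free subgroups likewise recover the exponent of treeable groups and of $3$-manifold groups. This covers pinched negatively curved manifolds of dimension at most three, and the bound on the dimension is sharp. For cocompact actions we give a necessary and sufficient condition. We then show that every smaller non-negative number is the exponent of a subgroup.
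\end{abstract}

\maketitle

\section{Introduction}

The \emph{critical exponent} of a group $\Gamma$ acting by isometries on a pointed metric space $(X,o)$ is
\begin{equation}
\delta(\Gamma)=\limsup_{R\to\infty}\frac{\log N_\Gamma(R)}{R},\qquad N_\Gamma(R)=\#\{g\in\Gamma : \Norm{g}\le R\},
\end{equation}
where $\Norm{g}=d(o,go)$. For a Kleinian group it governs the dimension of the conical limit set, the entropy of the geodesic flow and the bottom of the spectrum.

The exponent is best understood for Schottky groups. In negative curvature, it can always be approximated by the exponents of Schottky sub\emph{semigroups}. Schottky sub\emph{groups} always reach one half of it, but in general they do not reach all of it. This leaves the problem of deciding for which groups they do. The positive results known to us concern Fuchsian groups, lattices and cocompact actions (see \S\ref{sec:classical}). To our knowledge the problem has been open even when $\Gamma$ is itself free, for instance a geometrically infinite free group of isometries of $\Hyp^4$ or a distorted free subgroup of a word hyperbolic group. We solve it for these groups and for a much larger class, which is defined without reference to the action.

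Our setting is a proper geodesic Gromov hyperbolic space $X$. We call a group $\Gamma$ acting on $X$ by isometries \emph{discrete} if $N_\Gamma(R)$ is finite for all $R$, and \emph{non-elementary} if it contains two loxodromic elements without a common fixed point at infinity. We assume throughout that $\delta(\Gamma)<\infty$. This is automatic when $X$ is a Cayley graph or a simply connected manifold of pinched negative curvature.

\begin{defi}
A subgroup $H\le\Gamma$ is \emph{Schottky} if it is free of finite rank and the orbit map $h\mapsto ho$ is a quasi-isometric embedding. In other words, $H$ is free and convex cocompact. We write
\[
\sigma(\Gamma)=\sup\{\delta(H) : H\le\Gamma\text{ is Schottky}\}.
\]
\end{defi}

Two notions enter our criterion. The second is taken from Bowen \cite{BowenCheeger}.

\begin{defi}\label{defi:coamenable}
A family $\mathcal H$ of subgroups of $\Gamma$ is \emph{co-amenable} if for every finite $A\subset\Gamma$ and every $\epsilon>0$ there are $H\in\mathcal H$ and a finite non-empty $\Phi\subset H\backslash\Gamma$ such that
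\begin{equation}\label{eq:folner}
\#\{(x,a)\in\Phi\times A : xa\notin\Phi\}\le\epsilon|\Phi|.
\end{equation}
Note that $H$ may depend on $A$ and $\epsilon$.
\end{defi}

\begin{defi}
An \emph{invariant forest} on $\Gamma$ is a random graph without cycles, with vertex set $\Gamma$, whose law is invariant under left translations. The group is \emph{almost treeable} if for every finite $A\subset\Gamma$ and every $\epsilon>0$ there is an invariant forest in which each $a\in A$ is connected to $1$ with probability greater than $1-\epsilon$.
\end{defi}

A free group is almost treeable, since one may use its Cayley tree. So is every treeable group, that is, every group with a connected invariant forest.

\begin{thm}\label{thm:intro}
Let $\Gamma$ be discrete and non-elementary, with $\delta(\Gamma)<\infty$.
\begin{enumerate}
\item If the almost treeable subgroups of $\Gamma$ form a co-amenable family, then $\sigma(\Gamma)=\delta(\Gamma)$. If the action is cocompact, the converse also holds (Theorem \ref{thm:approx}).
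\item In particular, $\sigma(\Gamma)=\delta(\Gamma)$ if $\Gamma$ is free, treeable, free-by-amenable, or the fundamental group of a manifold of dimension at most three (Corollary \ref{cor:examples}).
\item The equality $\sigma=\delta$ holds for all complete $n$-manifolds of pinched negative curvature with non-elementary fundamental group if and only if $n\le3$ (Corollary \ref{cor:manifolds}).
\item If $\sigma(\Gamma)=\delta(\Gamma)$, then the exponents of Schottky subgroups are dense in $[0,\delta(\Gamma)]$, and every number in this interval is the exponent of a subgroup (Theorem \ref{thm:spectrum}).
\end{enumerate}
\end{thm}

The group need not be finitely generated, and it may contain parabolic and elliptic elements.

The proof rests on the observation that distortion has very little entropy. A path in a forest is determined by its endpoints. Hence only about $e^{\delta\eta m}$ paths of length $m$ from a given vertex can end within distance $\eta m$ of it in $X$. If $\eta$ is small, then deleting a tiny random proportion of the edges destroys nearly all such paths. This gives a forest of uniform quasi-geodesics (Theorem \ref{thm:pruning}), which we turn into a Schottky subgroup (Theorem \ref{thm:subgroups}). Finally we show that little of the exponent has been lost (Theorem \ref{thm:roblin}). The converse in (1) and the negative half of (3) follow from results in \cite{CDST} and \cite{BowenCheeger}.

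We review earlier work in \S\ref{sec:classical} and collect our tools in \S\ref{sec:groups}. Schottky subgroups are constructed in \S\ref{sec:schottky}, and the set of all exponents of subgroups is studied in \S\ref{sec:spectrum}.

\subsection{Classical Theory of the Critical Exponent}\label{sec:classical}

The method of studying $\delta(\Gamma)$ through convex cocompact subgroups goes back to Sullivan \cite{Sullivan}. It works well for Fuchsian groups, whose finitely generated subgroups are all geometrically finite. For general Kleinian groups, Bishop and Jones \cite{BJ} used a quasi-convex tree of orbit points in place of a subgroup. Mercat \cite{Mercat} and Yang \cite{Yang} showed that the tree may be taken to be the orbit of a free semigroup, and Mercat deduced that
\[
\sigma(\Gamma)\ge\tfrac12\,\delta(\Gamma).
\]

There are several obstructions to the equality $\sigma=\delta$. It fails for quaternionic hyperbolic lattices, by Corlette's gap theorem \cite{Corlette}. It also fails for lattices acting on $\Hyp^n$ with $n\ge4$ even, by a theorem of Bowen \cite{BowenCheeger}. In $\Hyp^3$, an orientation-preserving Schottky subgroup in our sense is a Schottky group in the usual sense \cite{Maskit}. Doyle \cite{Doyle} showed that the \emph{classical} ones, defined by round circles, have exponents bounded away from $2$. Thus the subgroups in Theorem \ref{thm:intro} cannot in general come from ping-pong with round discs.

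In the positive direction, Bowen \cite{BowenFree} proved that $\sigma=\delta$ for lattices acting on $\Hyp^2$ and $\Hyp^3$, by perturbing Schottky subgroups of the ambient Lie group into the lattice. Quasi-convex subgroups of infinite index and nearly full growth were found in free groups by Dahmani, Futer and Wise \cite{DFW}, and in compact special groups by Li and Wise \cite{LiWise}. The set of all growth rates of subgroups has been studied by Louvaris, Wise and Yehuda \cite{LWY}, by Tim\'ar \cite{Timar}, and by Coulon, Louvaris, Wise and Yehuda \cite{CLWY}.

The link between co-amenability and equality of exponents is due to Brooks \cite{Brooks} and Roblin \cite{Roblin}. It was extended in \cite{CDS,CDST,Coulon}. We need a version for families of subgroups and arbitrary discrete actions, which we prove in \S\ref{sec:roblin}.

\section{Discrete Groups of Isometries}\label{sec:groups}

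We will view a subgroup of $\Gamma$ through its orbit in $X$, through its coset space, and through the averaging operators on that coset space. This section records what we need about each.

\subsection{Quasi-Geodesics}

Write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. We fix a hyperbolicity constant $\Delta$ in the following form. On any two geodesics from $x$ to $y$ and from $x$ to $z$, the points at distance $r\le (y|z)_x$ from $x$ are within $\Delta$ of each other. We will use the Morse lemma and the local-to-global principle for quasi-geodesics.

\begin{lemma}[See Chapter 3 of \cite{CDP}]\label{lemma:local}
For every $L\ge1$ there are $N_0$ and $K\ge1$ with the following property. If $x_0,\dots,x_m\in X$ satisfy
\[
|i-j|/L-L\le d(x_i,x_j)\le L|i-j|\qquad\text{whenever }|i-j|\le N_0,
\]
then $d(x_i,x_j)\ge|i-j|/K-K$ for all $i$ and $j$.
\end{lemma}

\begin{thm}[Mercat \cite{Mercat}, Yang \cite{Yang}]\label{thm:semigroup}
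Let $\Gamma$ be discrete and non-elementary, and let $s<\delta(\Gamma)$. Then $\Gamma$ contains a finitely generated free subsemigroup whose orbit map is a quasi-isometric embedding and whose critical exponent exceeds $s$.
\end{thm}

Let $A(D,R)$ be the set of $a\in\Gamma$ such that $\Norm a\le R$ and some geodesic from $o$ to $ao$ lies within distance $D$ of $\Gamma o$. This set is closed under inversion. Theorem \ref{thm:semigroup} and the Morse lemma give the following.

\begin{cor}\label{cor:thick}
Let $\Gamma$ be discrete and non-elementary.
\begin{enumerate}
\item For every $s<\delta(\Gamma)$ there is $D$ such that $|A(D,R)|\ge e^{sR}$ for arbitrarily large $R$.
\item $\delta(\Gamma)$ is the supremum of the exponents of the finitely generated subgroups of $\Gamma$.
\end{enumerate}
\end{cor}

\subsection{Co-amenable Families}

Co-amenability of families is transitive, as it is for single subgroups.

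\begin{lemma}\label{lemma:transitive}
Let $\mathcal G$ be a co-amenable family of subgroups of $\Gamma$. For each $G\in\mathcal G$, let $\mathcal H_G$ be a co-amenable family of subgroups of $G$. Then $\bigcup_G\mathcal H_G$ is co-amenable in $\Gamma$.
\end{lemma}

\begin{proof}
Given $A\neq\emptyset$ and $\epsilon$, choose $G\in\mathcal G$ and $\Phi\subset G\backslash\Gamma$ satisfying \eqref{eq:folner} with $\epsilon/2$. Pick a representative $g_x$ of each $x\in\Phi$. When $a\in A$ and $xa\in\Phi$, write $g_xa=k(x,a)g_{xa}$ with $k(x,a)\in G$. Now choose $H\in\mathcal H_G$ and $\Psi\subset H\backslash G$ satisfying \eqref{eq:folner} for the finite set of all $k(x,a)$, with $\epsilon/(2|A|)$.

The set $\Phi'=\{yg_x : y\in\Psi,\ x\in\Phi\}\subset H\backslash\Gamma$ has $|\Psi||\Phi|$ elements. If $yg_xa\notin\Phi'$, then either $xa\notin\Phi$ or $yk(x,a)\notin\Psi$. Each alternative occurs for at most $\frac\epsilon2|\Psi||\Phi|$ triples $(y,x,a)$.
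\end{proof}

Let $\mathcal C$ be the smallest class of groups that contains the free groups and is closed under directed unions and under extensions with amenable quotient. If only elementary amenable quotients are allowed, one obtains Linnell's class \cite{Linnell}.

\begin{lemma}\label{lemma:class}
If $\Gamma\in\mathcal C$, then the free subgroups of $\Gamma$ form a co-amenable family.
\end{lemma}

\begin{proof}
The property is clear for free groups. A normal subgroup with amenable quotient forms a co-amenable family by F\o lner's criterion. The members of a directed union form a co-amenable family as well: take one containing $A$, and let $\Phi$ consist of the trivial coset. By Lemma \ref{lemma:transitive}, the property is preserved by both operations.
\end{proof}

The next result relies on geometrization and on the virtual fibering theorems, including Agol's \cite{Agol}.

\begin{thm}[Kielak--Linton \cite{KL}]\label{thm:KL}
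The fundamental group of every connected $3$-manifold belongs to Linnell's class, and hence to $\mathcal C$.
\end{thm}

For cocompact actions, large exponent forces co-amenability.

\begin{thm}[Coulon--Dougall--Schapira--Tapie \cite{CDST}; see also \cite{CDS}]\label{thm:CDST}
Let $\Gamma$ be discrete, non-elementary and cocompact on $X$. If $\mathcal H$ is a family of subgroups with $\sup_{H\in\mathcal H}\delta(H)=\delta(\Gamma)$, then $\bigoplus_{H\in\mathcal H}\ell^2(H\backslash\Gamma)$ has almost invariant vectors. Equivalently, $\mathcal H$ is co-amenable.
\end{thm}

\subsection{Averaging Operators}

For $H\le\Gamma$ and a finitely supported function $\mu$ on $\Gamma$, define an operator on $\ell^2(H\backslash\Gamma)$ by
\[
(\pi_H(\mu)f)(x)=\sum_{a\in\Gamma}\mu(a)f(xa).
\]
We write $\rho(\mu)$ for its norm when $H$ is trivial.

\begin{lemma}\label{lemma:norms}
Let $\mu$ be a symmetric probability measure supported on $\{g:\Norm g\le R\}$. For every $H\le\Gamma$,
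\[
\Norm{\pi_H(\mu)}\le\rho(\mu)\,e^{\delta(H)R/2}.
\]
\end{lemma}

\begin{proof}
Let $x=Hg$ and $H'=g^{-1}Hg$, so that $\delta(H')=\delta(H)$. The convolution power $\mu^{*k}$ has $\ell^2$-norm at most $\rho(\mu)^k$. By the Cauchy--Schwarz inequality,
\[
\langle\pi_H(\mu)^k1_x,1_x\rangle=\mu^{*k}(H')\le\rho(\mu)^kN_{H'}(kR)^{1/2}.
\]
The operator $\pi_H(\mu)$ is self-adjoint. Letting $k\to\infty$ through even integers, we find that the spectral measure of $1_x$ is supported in $[-b,b]$, where $b=\rho(\mu)e^{\delta(H)R/2}$. The vectors $1_x$ span a dense subspace, so the norm is at most $b$.
\end{proof}

The following estimate is modelled on Haagerup's inequality for free groups \cite{Haagerup}.

\begin{lemma}\label{lemma:schur}
For every $t>\delta(\Gamma)$ and every $D$ there is $C$ such that, for all $R\ge0$,
\[
\rho\bigl(1_{A(D,R)}\bigr)\le C(R+1)^2e^{tR/2}.
\]
\end{lemma}

\begin{proof}
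Put $A=A(D,R)$, and choose $C_0$ with $N_\Gamma(r)\le C_0e^{tr}$ for all $r\ge0$. Since $A$ is symmetric, the Schur test with the weight $e^{-t\Norm g/2}$ gives
\begin{equation}\label{eq:schur}
\rho(1_A)\le\sup_{g\in\Gamma}\ \sum_{a\in A}e^{t(\Norm g-\Norm{ga})/2}.
\end{equation}
Fix $g$ and a geodesic from $o$ to $g^{-1}o$. Put $j(a)=(g^{-1}o\,|\,ao)_o$. The term of $a$ in \eqref{eq:schur} equals $e^{t(j(a)-\Norm a/2)}$.

Fix integers $0\le i\le l\le R$, and suppose there are elements $a\in A$ with $\lfloor j(a)\rfloor=i$ and $\lfloor\Norm a\rfloor=l$. Let $y$ be the point of our geodesic at distance $i$ from $o$. For each such $a$, the point $y$ is within $\Delta$ of the point at distance $i$ from $o$ on any geodesic to $ao$. It follows that $d(y,ao)\le l-i+1+\Delta$. It also follows that $d(y,\gamma o)\le D+\Delta$ for some $\gamma\in\Gamma$, which we can choose independently of $a$. Hence
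\[
\Norm{\gamma^{-1}a}\le l-i+1+D+2\Delta.
\]
So there are at most $C_0e^{t(l-i+1+D+2\Delta)}$ such elements, and each contributes at most $e^{t(i+1-l/2)}$. Together they contribute at most $C_0e^{t(2+D+2\Delta)}e^{tR/2}$. There are at most $(R+1)^2$ pairs $(i,l)$.
\end{proof}

\section{Schottky Subgroups}\label{sec:schottky}

Fix a discrete group $\Gamma$ with $\delta(\Gamma)<\infty$. In \S\ref{sec:pruning} and \S\ref{sec:forests} it may be elementary. A \emph{path} in a forest on $\Gamma$ is a sequence $g_0,\dots,g_m$ of distinct vertices in which consecutive terms are adjacent. Its \emph{length} is $m$, and its \emph{steps} are the elements $g_{i-1}^{-1}g_i$.

\subsection{Pruning Theorem}\label{sec:pruning}

We first remove the distortion from an invariant forest while keeping almost all of its short connections.

\begin{thm}[Pruning Theorem]\label{thm:pruning}
Let $\Gamma$ be almost treeable, let $A\subset\Gamma$ be finite, and let $0<\epsilon<1$. There are an invariant forest $\For$, a finite symmetric set $E\subset\Gamma$, and constants $\lambda,L\ge1$ such that:
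\begin{enumerate}
\item all steps of $\For$ belong to $E$;
\item every path $g_0,\dots,g_m$ of $\For$ satisfies $m/L-L\le d(g_0o,g_mo)\le Lm$;
\item for each $a\in A$, with probability greater than $1-\epsilon$, the forest $\For$ contains a path of length at most $\lambda$ from $1$ to $a$.
\end{enumerate}
\end{thm}

\begin{proof}
Start with an invariant forest that connects $1$ to each $a\in A$ with probability greater than $1-\epsilon/3$. The group $\Gamma$ is countable, so this remains true if we only allow paths of length at most $\lambda$ with steps in $E$, for a large integer $\lambda$ and a large finite symmetric set $E$. Delete the edges whose steps are not in $E$, and call the result $\For_0$. Let $U$ be the finite set of products of at most $\lambda$ elements of $E$.

Put $p=\epsilon/(3\lambda)$. Form $\For_1$ by deleting each edge of $\For_0$ independently with probability $p$. Choose $t>\delta(\Gamma)$ and $C_0$ with $N_\Gamma(r)\le C_0e^{tr}$ for all $r\ge 0$. Put $\eta=p/(2t)$, and take $n\ge1$ so large that
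\begin{equation}\label{eq:tail}
\sum_{m\ge n}C_0e^{-pm/2}\le\frac{\epsilon}{3|U|}.
\end{equation}
Call a path $g_0,\dots,g_m$ \emph{slow} if $m\ge n$ and $d(g_0o,g_mo)<\eta m$. Call a vertex \emph{bad} if a slow path of $\For_1$ starts there.

Condition on $\For_0$. Since $\For_0$ is a forest, a path from $g$ is determined by its last vertex. Hence at most $N_\Gamma(\eta m)\le C_0e^{pm/2}$ slow paths of $\For_0$ of length $m$ start at $g$. Each survives in $\For_1$ with probability $(1-p)^m\le e^{-pm}$. By \eqref{eq:tail},
\[
\Prob(g\text{ is bad})\le\frac{\epsilon}{3|U|}.
\]

Let $\For$ be obtained from $\For_1$ by deleting all edges at bad vertices. It is an invariant forest that satisfies (1) and has no slow path. Therefore $d(g_0o,g_mo)\ge\eta m-\eta n$ along every path. This gives (2) as soon as $L$ exceeds $1$, $1/\eta$, $\eta n$ and $\max_{e\in E}\Norm e$.

Finally, with probability greater than $1-\epsilon/3$, the forest $\For_0$ contains a path of length at most $\lambda$ from $1$ to $a$. The probability that it loses an edge in the first deletion is at most $\lambda p=\epsilon/3$. Its vertices lie in $U$, and the probability that $U$ contains a bad vertex is at most $\epsilon/3$. This proves (3).
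\end{proof}

\subsection{From Forests to Subgroups}\label{sec:forests}

We now replace the random forest by a finite graph with nearly the same local statistics. The construction by integer weights is due to Bowen (see \S2 of \cite{BowenFree}) and Elek \cite{Elek}.

\begin{thm}\label{thm:subgroups}
If $\Gamma$ is almost treeable, then its Schottky subgroups form a co-amenable family.
\end{thm}

\begin{proof}
Let $A\subset\Gamma$ be finite and non-empty, and let $0<\epsilon<1$. Apply Theorem \ref{thm:pruning} with $\epsilon/|A|$ to obtain $\For$, $E$, $\lambda$ and $L$. Let $N_0$ and $K$ be given by Lemma \ref{lemma:local}, and fix an integer $N\ge\max(N_0,K^2,\lambda)$.

For $g\in\Gamma$, take the ball of radius $N$ about $g$ in $\For$, and translate it by $g^{-1}$. We call the resulting tree $T(g)$ the \emph{type} of $g$. Its vertices lie in $\Gamma$ and include $1$. There are finitely many possible types, because $E$ is finite. Define
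\begin{align*}
w(\tau)&=\Prob\bigl(T(1)=\tau\bigr),\\
w(\tau,e,\tau')&=\Prob\bigl(T(1)=\tau,\ \{1,e\}\text{ is an edge},\ T(e)=\tau'\bigr),
\end{align*}
and discard the types and triples of weight zero. We have
\begin{equation}\label{eq:weights}
w(\tau,e,\tau')=w(\tau',e^{-1},\tau),\qquad \sum_{\tau'}w(\tau,e,\tau')=w(\tau).
\end{equation}
The first equation follows from invariance, and the second holds whenever $e$ is a neighbor of $1$ in $\tau$. Write $|A\setminus\tau|$ for the number of elements of $A$ that are not vertices of $\tau$. Part (3) of Theorem \ref{thm:pruning} gives
\begin{equation}\label{eq:average}
\sum_\tau w(\tau)\,|A\setminus\tau|<\epsilon\sum_\tau w(\tau).
\end{equation}
The equations \eqref{eq:weights} are linear and homogeneous with integer coefficients, so their rational solutions are dense among their real solutions. After scaling, we obtain positive even integers $W(\tau)$ and $W(\tau,e,\tau')$ satisfying \eqref{eq:weights} and \eqref{eq:average}.

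We build a finite graph $G$, possibly with loops and multiple edges. Take $W(\tau)$ vertices of each type $\tau$. Give each of them one half-edge labelled $e$ for every neighbor $e$ of $1$ in $\tau$. Divide the half-edges labelled $e$ at vertices of type $\tau$ into classes $(\tau,e,\tau')$ of size $W(\tau,e,\tau')$. Then join the members of the class $(\tau,e,\tau')$ bijectively to those of $(\tau',e^{-1},\tau)$. If the two classes coincide, pair the members among themselves, which is possible as their number is even.

An oriented edge of $G$ carries the label of its initial half-edge, and its reverse carries the inverse label. The \emph{value} of an edge path is the product of its labels. It is unchanged when a backtrack is removed. The labels at a vertex are distinct, so an edge path is reduced exactly when no label $e$ is followed by $e^{-1}$.

We claim that the following holds for $m\le N$ and every vertex $v$, of type $\tau$ say.
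\begin{itemize}
\item[$(*)$] A sequence $(e_1,\dots,e_m)$ labels a reduced edge path from $v$ if and only if it is the sequence of steps of a path from $1$ in $\tau$.
\end{itemize}
For $m\le1$ this is the definition of $G$. For $m>1$, either condition requires $e_1$ to be a neighbor of $1$ in $\tau$. Let $v'$, of type $\tau'$, be the end of the edge labelled $e_1$ at $v$. Since $w(\tau,e_1,\tau')>0$, the trees $\tau$ and $e_1\tau'$ are the balls of radius $N$ about $1$ and $e_1$ in one and the same forest. So the paths of length $m$ from $1$ in $\tau$ with first step $e_1$ correspond to the paths of length $m-1$ from $1$ in $\tau'$ with first step different from $e_1^{-1}$. Applying $(*)$ for $m-1$ at $v'$ completes the induction.

Let $g$ be the value of a reduced edge path of length $m>0$. By $(*)$ and part (2) of Theorem \ref{thm:pruning}, the values of its initial segments move $o$ along a sequence to which Lemma \ref{lemma:local} applies. Hence
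\begin{equation}\label{eq:global}
\Norm g\ge m/K-K.
\end{equation}
Moreover, $g\ne1$. This follows from $(*)$ if $m\le N$, and from \eqref{eq:global} if $m>N\ge K^2$.

By \eqref{eq:average}, some component $G_0$ of $G$ has the property that $|A\setminus\tau|$ has average less than $\epsilon$ over its vertices. Fix a vertex $v_0$ of $G_0$. We have just seen that taking values is an injective homomorphism $\pi_1(G_0,v_0)\to\Gamma$. Its image $H$ is free of finite rank. Word length in $\pi_1(G_0,v_0)$ is comparable to the length of reduced loops, so $H$ is Schottky by \eqref{eq:global}.

For a vertex $v$ of $G_0$, let $x(v)\in H\backslash\Gamma$ be the coset of the value of an edge path from $v_0$ to $v$. If $x(v)=x(v')$, then some edge path from $v$ to $v'$ has value $1$. Its reduction has length zero, so $v=v'$. Thus $x$ is a bijection from the vertices of $G_0$ onto a finite set $\Phi\subset H\backslash\Gamma$. If $a$ is a vertex of the type of $v$, then by $(*)$ some edge path from $v$ has value $a$, and so $x(v)a\in\Phi$. Our choice of $G_0$ now gives \eqref{eq:folner}.
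\end{proof}

\begin{remark}
Hyperbolicity was used only through Lemma \ref{lemma:local}, but it cannot simply be dropped. Osin \cite{Osin} embedded every countable torsion-free group in a finitely generated torsion-free group with two conjugacy classes. There every non-trivial element is conjugate to its square, and hence is distorted. A non-abelian free subgroup acts on the Cayley graph with finite exponent, yet none of its non-trivial subgroups is quasi-isometrically embedded.
\end{remark}

\subsection{Roblin-Type Theorem}\label{sec:roblin}

Roblin \cite{Roblin} proved, for CAT$(-1)$ spaces, that a normal subgroup with amenable quotient has full exponent. Here is the version we need.

\begin{thm}\label{thm:roblin}
If $\Gamma$ is non-elementary and $\mathcal H$ is a co-amenable family of subgroups, then
\[
\sup_{H\in\mathcal H}\delta(H)=\delta(\Gamma).
\]
\end{thm}

\begin{proof}
Let $s<\delta(\Gamma)<t$. By Corollary \ref{cor:thick} there is $D$ such that $A=A(D,R)$ has at least $e^{sR}$ elements for arbitrarily large $R$. Fix such an $R$, and let $\mu$ be the uniform probability measure on $A$. Lemma \ref{lemma:schur} gives
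\[
\rho(\mu)\le C(R+1)^2e^{(t/2-s)R},
\]
with $C$ independent of $R$. Choose $H\in\mathcal H$ and $\Phi$ satisfying \eqref{eq:folner} with $\epsilon=1/2$. Then $\langle\pi_H(\mu)1_\Phi,1_\Phi\rangle\ge|\Phi|/2$. By Lemma \ref{lemma:norms},
\[
\tfrac12\le\Norm{\pi_H(\mu)}\le C(R+1)^2e^{(t/2-s+\delta(H)/2)R}.
\]
Therefore
\[
\delta(H)\ge2s-t-\frac2R\log\bigl(2C(R+1)^2\bigr).
\]
Let $R\to\infty$, and then let $s$ and $t$ tend to $\delta(\Gamma)$.
\end{proof}

\subsection{Schottky Approximation Theorem}

We can now prove the main result.

\begin{thm}\label{thm:approx}
Let $\Gamma$ be discrete and non-elementary, with $\delta(\Gamma)<\infty$. The following are equivalent:
\begin{enumerate}
\item the almost treeable subgroups of $\Gamma$ form a co-amenable family;
\item the free subgroups of $\Gamma$ form a co-amenable family;
\item the Schottky subgroups of $\Gamma$ form a co-amenable family.
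\end{enumerate}
They imply that $\sigma(\Gamma)=\delta(\Gamma)$. If $\Gamma$ is cocompact on $X$, they are equivalent to this equality.
\end{thm}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1). Every subgroup of $\Gamma$ is discrete and has finite exponent. We may therefore apply Theorem \ref{thm:subgroups} to each almost treeable subgroup, and Lemma \ref{lemma:transitive} shows that (1) implies (3). By Theorem \ref{thm:roblin}, (3) implies $\sigma(\Gamma)=\delta(\Gamma)$. In the cocompact case, Theorem \ref{thm:CDST} gives the converse.
\end{proof}

Conditions (1) and (2) do not mention $X$. In particular, if a non-elementary word hyperbolic group satisfies $\sigma=\delta$ on one Cayley graph, then it does so for every discrete non-elementary action of finite exponent.

\begin{cor}\label{cor:examples}
Let $\Gamma$ be discrete and non-elementary, with $\delta(\Gamma)<\infty$. If $\Gamma$ is almost treeable or belongs to $\mathcal C$, then $\sigma(\Gamma)=\delta(\Gamma)$. This includes free-by-amenable groups, fundamental groups of manifolds of dimension at most three, and groups isomorphic to discrete subgroups of $\Isom(\Hyp^3)$.
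\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{thm:approx} and Lemma \ref{lemma:class}. The fundamental group of a manifold of dimension at most three is that of a $3$-manifold, so it lies in $\mathcal C$ by Theorem \ref{thm:KL}. By Selberg's lemma, a finitely generated discrete subgroup of $\Isom(\Hyp^3)$ has a $3$-manifold group as a normal subgroup of finite index. An arbitrary discrete subgroup is the directed union of its finitely generated subgroups.
\end{proof}

\begin{cor}\label{cor:manifolds}
Let $n\ge2$. The equality $\sigma(\pi_1M)=\delta(\pi_1M)$ holds for every complete $n$-manifold $M$ of pinched negative curvature with non-elementary fundamental group if and only if $n\le3$.
\end{cor}

\begin{proof}
The universal cover of $M$ is a proper geodesic hyperbolic space, and $\delta(\pi_1M)<\infty$ by volume comparison. For $n\le3$, apply Corollary \ref{cor:examples}.

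For $n\ge4$, let $\Gamma$ be a torsion-free cocompact lattice in $\Isom^+(\Hyp^4)$, acting on $\Hyp^n$ and preserving a totally geodesic $\Hyp^4$. Then $\delta(\Gamma)=3$. Bowen \cite{BowenCheeger} proved that there is $d_4<3$ such that the limit set of every geometrically finite free subgroup of $\Isom(\Hyp^4)$ has Hausdorff dimension at most $d_4$. For a convex cocompact group this dimension equals the exponent \cite{Sullivan}. Hence $\sigma(\Gamma)\le d_4<3$.
\end{proof}

\section{The Growth Spectrum}\label{sec:spectrum}

The \emph{growth spectrum} of $\Gamma$ is the set of exponents of its subgroups. Theorem \ref{thm:approx} lets us determine it for actions that are far from convex cocompact, by working inside a Schottky subgroup. The argument inside a Schottky group belongs to the convex cocompact theory, for which see \cite{CLWY,LWY,Timar}. We claim no novelty for that step, and include a proof to keep the paper self-contained.

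\subsection{Folded Graphs}

Let $F\le\Gamma$ be a Schottky subgroup of rank at least two. Fix a basis, and write $|g|$ for word length. By the definition of a Schottky subgroup and the Morse lemma, there is $c\ge1$ such that
\begin{equation}\label{eq:additive}
|g|\le c(\Norm g+1),\qquad \Norm{gh}\ge\Norm g+\Norm h-c\quad\text{if }|gh|=|g|+|h|.
\end{equation}
A \emph{folded graph} is a finite connected graph whose oriented edges are labelled by basis elements and their inverses. Reversing an edge inverts its label, and distinct edges leaving a vertex have distinct labels. The loops at a base vertex of a folded graph $G$ form a finitely generated subgroup of $F$, and every finitely generated subgroup arises in this way. These subgroups are Schottky. We write $\delta(G)$ for the exponent, which does not depend on the base vertex.

The point of the next lemma is that the bound is uniform in the subgroup.

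\begin{lemma}\label{lemma:uniform}
For $H\le F$, $g\in F$ and $T\ge0$, the coset $Hg$ has at most $(cT+c+1)^3e^{\delta(H)T}$ elements of norm at most $T$.
\end{lemma}

\begin{proof}
Let $P$ be the set of these elements, which we may assume non-empty. Let $\mu$ and $\check\mu$ be the uniform probability measures on $P$ and $P^{-1}$. The measure $\mu*\check\mu$ is symmetric and is supported on elements of $H$ of norm at most $2T$. Hence $\Norm{\pi_H(\mu*\check\mu)}=1$, and Lemma \ref{lemma:norms}, applied to the group $F$, gives $1\le\rho(\mu)^2e^{\delta(H)T}$.

Haagerup's inequality \cite{Haagerup} states that $\rho(f)\le(j+1)\Norm f_2$ if $f$ is supported on words of length $j$. Summing over $j\le cT+c$ and using the Cauchy--Schwarz inequality, we get $\rho(\mu)^2\le(cT+c+1)^3/|P|$.
\end{proof}

Call an edge $e$ of a folded graph $G$ \emph{$r$-isolated} if $G-e$ is connected and every reduced edge path has at least $r$ edges between any two successive traversals of $e$.

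\begin{lemma}\label{lemma:jump}
For every $\epsilon>0$ there is $r$ such that $\delta(G)\le\delta(G-e)+\epsilon$ for every folded graph $G$ and every $r$-isolated edge $e$.
\end{lemma}

\begin{proof}
Put $s=\delta(G-e)+\epsilon$, so that $s\le\delta(F)+\epsilon$. The words read along reduced edge paths of $G-e$ between two given vertices lie in one coset of a subgroup of exponent $s-\epsilon$. By Lemma \ref{lemma:uniform}, the sum of $e^{-s\Norm p}$ over these words $p$ is finite. By \eqref{eq:additive}, the part of the sum with $|p|\ge r$ is at most
\[
\theta(r)=e^{\delta(F)+\epsilon}\sum_{T\ge r/c-1}(cT+c+1)^3e^{-\epsilon T},
\]
where $T$ runs over integers. This quantity is independent of $G$ and tends to $0$ as $r\to\infty$.

A reduced loop in $G$ that traverses $e$ exactly $k\ge1$ times has the form $p_0e^{\pm1}p_1\cdots e^{\pm1}p_k$. Here the $p_i$ lie in $G-e$, and $|p_i|\ge r$ for $0<i<k$. By \eqref{eq:additive}, its norm is at least $\sum_i\Norm{p_i}-2ck$. The sum of $e^{-s\Norm\cdot}$ over such loops is therefore at most a constant times $(2e^{2cs})^k\theta(r)^{k-1}$. Choose $r$ so that $2e^{2c(\delta(F)+\epsilon)}\theta(r)<1$. Then the sum over all reduced loops at the base vertex converges, and so $\delta(G)\le s$.
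\end{proof}

\begin{lemma}\label{lemma:step}
Let $H\le F$ be finitely generated, with $\delta(H)<\alpha<\delta(F)$. For every $\epsilon>0$ there is a finitely generated $H'$ with $H\le H'\le F$ and $\alpha-\epsilon\le\delta(H')<\alpha$.
\end{lemma}

\begin{proof}
We may assume that $\epsilon<\delta(F)-\alpha$. Take $r$ from Lemma \ref{lemma:jump}. Since $F$ is residually finite, some finite quotient has a Cayley graph $Q$ of girth greater than $r$. All degrees in $Q$ are even, so no edge separates it. Thus every edge of $Q$ is $r$-isolated. Remove one edge $e$, say the one with label $y$ leaving a vertex $v$. Then
\[
\delta(Q-e)\ge\delta(Q)-\epsilon=\delta(F)-\epsilon>\alpha.
\]

Let $B$ be a folded graph representing $H$. The subgroup $H$ has infinite index, so there are a vertex $u$ of $B$ and a letter $x$ such that no edge labelled $x$ leaves $u$. Join $u$ to $v$ by an arc of length at least $r$ that spells a reduced word beginning with $x$ and ending with $y^{-1}$. The union of $B$, the arc and $Q-e$ is a folded graph.

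Let $G_0$ consist of $B$, the arc and a spanning tree of $Q-e$. It represents $H$. Add the remaining edges of $Q-e$ one at a time to obtain $G_0\subset G_1\subset\dots\subset G_k$. Every cycle in these graphs lies either in $Q$, where it has length greater than $r$, or in $B$, at the far end of the arc. Hence each new edge is $r$-isolated, and $\delta(G_{i+1})\le\delta(G_i)+\epsilon$. Since $\delta(G_0)<\alpha<\delta(G_k)$, the last $G_i$ with $\delta(G_i)<\alpha$ represents a suitable $H'$.
\end{proof}

\subsection{Realization of All Exponents}

\begin{thm}\label{thm:spectrum}
Let $\Gamma$ be discrete, with $\delta(\Gamma)<\infty$. Every $\alpha\in[0,\sigma(\Gamma))$ is the exponent of a free subgroup of $\Gamma$, and is a limit of exponents of Schottky subgroups. In particular, under the equivalent conditions of Theorem \ref{thm:approx}, the growth spectrum of $\Gamma$ is $[0,\delta(\Gamma)]$.
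\end{thm}

\begin{proof}
For $\alpha=0$ take the trivial subgroup. Otherwise choose a Schottky subgroup $F$ with $\delta(F)>\alpha$. Its rank is at least two. Starting from the trivial subgroup, Lemma \ref{lemma:step} produces finitely generated subgroups $H_1\le H_2\le\cdots$ of $F$ with $\delta(H_i)<\alpha$ and $\delta(H_i)\to\alpha$. Their union $H$ is free and non-elementary. Every finitely generated subgroup of $H$ lies in some $H_i$, so $\delta(H)=\alpha$ by Corollary \ref{cor:thick}. For the last statement, note that the value $\delta(\Gamma)$ is attained by $\Gamma$ itself.
\end{proof}

For example, every non-elementary Kleinian group $\Gamma\le\Isom(\Hyp^3)$, finitely generated or not, has free subgroups of every exponent in $[0,\delta(\Gamma))$. The limit sets of its Schottky subgroups have Hausdorff dimensions that are dense in this interval.

Two questions remain. The first asks whether the criterion of Theorem \ref{thm:approx} can be simplified.

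\begin{question}
Is every word hyperbolic group with $\sigma=\delta$ itself almost treeable?
\end{question}

The second concerns groups for which free subgroups do not suffice. In a cube complex one can delete hyperplanes in place of edges, but we know no substitute for the finite graph of \S\ref{sec:forests}.

\begin{question}
Let $\Gamma$ be a word hyperbolic group that acts geometrically on a CAT$(0)$ cube complex. For every discrete non-elementary action of $\Gamma$ on $X$ with finite exponent, is $\delta(\Gamma)$ the supremum of the exponents of the convex cocompact subgroups?
\end{question}

\end{document}
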